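# Betti numbers of high-degree embeddings: the Ein–Erman–Lazarsfeld conjecture fails in every dimension at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ein, Erman and Lazarsfeld conjectured that every row of the Betti table of a very positive embedding is asymptotically Gaussian. We show that this is false for every smooth complex projective variety of dimension at least two, including $\mathbb P^2$. In odd dimension the middle row is Gaussian, with a tangent number as its constant, and the other rows are negligible. For surfaces and threefolds we find the leading term of the Betti table in every column $p\sim tr$, $0<t<1$.

## 1. Introduction

De Loera, Petrović, Silverstein, Stasi and Wilburne [DPSSW] introduced random monomial ideals to understand the typical behaviour of large ideals. Among their motivations is the random Betti table model of [EEL]. That model was built to support a conjecture about the large ideals that occur in geometry, and this conjecture is our subject.

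Let $X$ be a smooth irreducible complex projective variety of dimension $n$. Let $A$ be an ample divisor and $P$ any divisor. Put $L_d=dA+P$ and $r=h^0(L_d)-1$. Let $k_{p,q}=\dim K_{p,q}(X,L_d)$ be the number of minimal $p$-th syzygies of degree $p+q$.

**Conjecture** [EEL, Conjecture B]. For each $1\le q\le n$ there is a function $F_q(d)$ such that $F_q(d)\,k_{p_d,q}\to \exp(-a^2/2)$ whenever $(2p_d-r)/\sqrt r\to a$.

### Previous results

- The conjecture holds for curves [EEL]. Erman and Yang [EY] proved an analogue for the first row of a family of random monomial ideals.
- Ein–Lazarsfeld [EL1] and Park [Pa] determined asymptotically which $k_{p,q}$ are nonzero. In each row $1\le q\le n$, almost all are.
- Erman [Er] estimated the total Betti numbers $\sum_qk_{p,q}$ up to factors polynomial in $r$.
- Bruce [Br] showed that the analogous statement fails in row 2 for $\mathcal O(d,2)$ on Hirzebruch surfaces. That growth is only semi-ample, so it lies outside the conjecture.

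Computations for $\mathbb P^2$ appeared to support the conjecture [BEGY]. To my knowledge it had been neither proved nor refuted for any row of any variety with $n\ge2$; see [EL2, §3] and [Pa, §4].

### New results

Write $x_+=\max(x,0)$.

**Theorem A.** Let $n=2$. Uniformly for $t=p/r$ in a compact subset of $(0,1)$,
$$k_{p,1}=\binom rp\Big((1-t)(1-2t)_+\,r+O(\sqrt r)\Big),\qquad k_{p,2}=\binom rp\Big(\frac{(1-t)^2}{t}(2t-1)_+\,r+O(\sqrt r)\Big).$$
The conjecture fails for both rows, for all $X$, $A$ and $P$.

**Theorem B.** Let $n\ge3$ and $P=0$, and let $mA$ be base-point free. There is $c>0$ such that, for all large multiples $d$ of $m$,
$$k_{p,1}\le \exp(-c\,d^{\,n-3/2})\binom rp\qquad(0.495\,r\le p\le r).$$
The conjecture fails for $q=1$.

**Theorem C.** Let $n\ge 1$, and write $\tan x=\sum T_nx^n/n!$. If $p/r\to1/2$, then
$$\frac{k_{p,q}}{r\binom rp}\longrightarrow\begin{cases}T_n/2^n&\text{if }q=(n+1)/2,\\0&\text{otherwise.}\end{cases}$$
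In particular, for odd $n$ the conjecture holds in row $q=(n+1)/2$, where
$$k_{p_d,q}\sim T_n\,2^{r-n}\sqrt{2r/\pi}\,\exp(-a^2/2).$$

**Theorem D.** Let $n=3$. The points $(3\pm\sqrt3)/6$ divide $(0,1)$ into consecutive intervals $I_1,I_2,I_3$. If $p/r\to t\in(0,1)$ and $1\le q\le 3$, then
$$\frac{k_{p,q}}{r\binom rp}\longrightarrow\begin{cases}(1-t)^q\,t^{1-q}\,|1-6t+6t^2|&\text{if }t\in I_q,\\0&\text{otherwise.}\end{cases}$$

The Hilbert function determines only alternating sums of Betti numbers, so the work lies in upper bounds. We obtain them by degenerating the Koszul complex until a weighted Betti number is bounded by an expectation over a random subset of a basis. For monomial ideals, such a reading of Betti numbers comes from Hochster's formula, as in [EY].

For $n\ge3$ we do not decide the conjecture in rows other than $1$ and $(n+1)/2$. For $n\geq 4$ we do not find the leading term away from $p\sim r/2$.

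## 2. Weighted Betti numbers

Fix $0<t<1$ and put $\theta=t/(1-t)$. A *random subset* contains each element independently with probability $t$.

Let $V$ be a vector space of dimension $v$. Let $M$ be a nonnegatively graded $\operatorname{Sym}V$-module with finite-dimensional pieces. We call elements of $V$ *variables*. The group $K_{p,q}(M)$ is the homology of
$$\Lambda^{p+1}V\otimes M_{q-1}\to\Lambda^pV\otimes M_q\to\Lambda^{p-1}V\otimes M_{q+1}.$$
The *weight* of a graded subquotient $Z$ of $\Lambda V\otimes W$ is
$$\|Z\|=\sum_p t^p(1-t)^{v-p}\dim Z_p .$$
Put $\beta_q(M)=\|K_{\bullet,q}(M)\|$. We write $\beta_q(X)$ when $M$ is the section ring of $L_d$ and $V=H^0(L_d)$, so that $v=r+1$.

For a bilinear map $V\otimes W\to W'$, let $z(W,V)$ be the weight of the kernel of $\Lambda V\otimes W\to\Lambda V\otimes W'$. This is $\beta_1$ of a two-term module.

When $V$ consists of sections or functions, the differential is $F\mapsto\psi F$, where $\psi(x)$ is contraction with evaluation at $x$. Summands $V_j$ of $V$ give anticommuting operators $\psi_j$.

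We use five elementary rules.

**(W1)** We have $\beta_q(M)\le\dim M_q$. For $M'\subset M$, the long exact sequence gives
$$\beta_q(M)\le\beta_q(M')+\beta_q(M/M'),\qquad \beta_q(M')\le\beta_q(M)+\theta^{-1}\beta_{q-1}(M/M').$$

**(W2)** Restricting the variables along a linear map $V'\to V$ cannot decrease $\beta_q$, and preserves it if the map is onto. For a hyperplane $V'$, the mapping cone gives $k_{p,q}(V)\le k_{p,q}(V')+k_{p-1,q}(V')$. For a surjection, the homology is tensored with the exterior algebra of the kernel.

**(W3)** Passing to the associated graded of compatible finite filtrations on $V$ and the $M_q$ cannot decrease $\beta_q$.

**(W4)** Over $V\oplus V'$, the Künneth formula gives $\beta_q(M\otimes N)=\sum_{i+j=q}\beta_i(M)\beta_j(N)$.

**(W5)** Order a basis of $V$, and order its subsets of each size lexicographically. The *first set* of a nonzero homogeneous $F=\sum_S\mathbf e_S\otimes F_S$ is the first $S$ with $F_S\ne0$. Suppose that every $F\in Z\subset\Lambda V\otimes W$ with first set $S$ has $F_S$ in a subspace $W_S$. Filtering by $S$ gives $\|Z\|\le\mathbb E\dim W_S$, where $S$ is random.

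**Lemma 1.** Let $Z\subset\Lambda V\otimes W$ be graded and closed under contraction by $V^*$. Put $\zeta_p=\dim Z_p/\binom vp$. Then $\zeta_{p'}\le\min(\zeta_p,\zeta_p^{p'/p})$ for $p'\ge p\ge1$.

*Proof.* Filtering $W$ by a full flag reduces us to $W=\mathbb C$, since $\sum x_i^s\le(\sum x_i)^s$ for $x_i\ge 0$ and $s\ge1$. Then $Z^\perp$ is an ideal of $\Lambda V^*$. Passing to its initial ideal shows that $\zeta_p$ is the proportion of $p$-sets lying in a simplicial complex. For these proportions, $\zeta_{p'}\le\zeta_p^{p'/p}$ is the Bollobás–Thomason inequality [BT]. ∎

**Lemma 2.** Suppose $\dim M_{q-1}$ and $\dim M_q$ are $O(v)$. For $t$ and $p/v$ in a compact subset of $(0,1)$,
$$k_{p,q}\Big/\binom vp=\beta_q(M)+O\big(|p-tv|+\sqrt v\big).$$

*Proof.* For $j=q-1,q$, let $u_p^j\binom vp$ be the rank of the differential on $\Lambda^pV\otimes M_j$. Its kernel and image are closed under contraction. By Lemma 1, $u^j_p$ is nondecreasing and $u^j_p(v-p+1)/p$ is nonincreasing. Since $u_p^j=O(v)$, we get $u^j_{p+1}-u^j_p=O(1)$ on compact ranges of $p/v$. Hence
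$$k_{p,q}\Big/\binom vp=\dim M_q-u^q_p-\frac{v-p}{p+1}\,u^{q-1}_{p+1}$$
changes by $O(1)$ at each step. The number $\beta_q$ is its mean under $\mathrm{Bin}(v,t)$. ∎

For large $d$ we have $K_{p,q}(X,L_d)=0$ if $q>n+1$, and $K_{p,n+1}=0$ unless $p=r-O(1)$ [EL1, §5].

Define the Eulerian polynomial $E_n$ by $\sum_{j\ge1}j^nx^j=xE_n(x)/(1-x)^{n+1}$. The Hilbert series of the section ring equals $(1-x)^{-v}\sum(-1)^pk_{p,q}x^{p+q}$. Evaluating this rational function at $x=-\theta$ and using Riemann–Roch gives
$$\sum_{q=1}^n(-\theta)^{q-1}\beta_q(X)=r(1-t)^{n+1}E_n(-\theta)+O(d^{n-1}).\tag{1}$$
The main term is $r(1-t)^2(1-2t)$ for $n=2$, and $r(1-t)^2(1-6t+6t^2)$ for $n=3$.

## 3. Surfaces

Let $t$ lie in a fixed compact subset of $(0,1)$, and put $\kappa=(1-t)^2(1-2t)_+$. Let $B_j$ be the space of ternary forms of degree $j$, and put $z(d)=z(B_{d-1},B_d)$.

**Proposition 3.** $z(d)\le\kappa d^2/2+O(d)$.

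*Proof.* Fix $\varepsilon>0$ with $\varepsilon\le\min(t,1-t)/2$ throughout the compact set. Put $e=\lfloor\varepsilon d\rfloor$. It suffices to prove, for large $d$, that
$$z(d)\le z(d-e)+\kappa(ed-e^2/2)+O(d).\tag{2}$$
Indeed, the main terms then telescope and the errors form a geometric series.

Let $C=\{\sigma=0\}$ be an irreducible rational plane curve of degree $e$ with $\delta=\binom{e-1}2$ nodes.

*Step 1: degeneration along $C$.* Use decreasing filtrations with the following levels.

- Variables: $B_d\supset\sigma B_{d-e}$, at levels $0,2$.
- Source: $B_{d-1}\supset\sigma B_{d-e-1}$, at levels $0,1$.
- Target: $B_{2d-1}\supset\sigma B_{2d-e-1}\supset\sigma^2B_{2d-2e-1}$, at levels $0,2,3$.

These are compatible with multiplication, and the associated graded splits into two summands. By (W2) and (W3), $z(d)\le z(d-e)+\|Z\|$, where
$$Z=\{F\in\Lambda V_1\otimes\Lambda V_2\otimes H^0(\mathcal O_C(d-1)):\ \psi_1F=\psi_2F=0\}.$$
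Here $V_i=H^0(\mathcal O_C(d_i))$, with $d_1=d$ and $d_2=d-e$.

*Step 2: random points.* Put $H=H^0(\mathcal O_C(e-1))$ and $\mathcal M=\ker(H\otimes\mathcal O_C\to\mathcal O_C(e-1))$. Choose general forms $g_i$ of degree $d_i-e+1$. Each cuts out a set $\Gamma_i$ of $N_i=e(d_i-e+1)$ smooth points of $C$.

Since $H^1(\mathcal O_C(e-1))=0$, we can split $V_i=g_iH\oplus\mathbb C^{\Gamma_i}$, with the basis of the second summand dual to the points. Expand
$$F=\sum_{S\subset\Gamma_1\sqcup\Gamma_2}\mathbf e_S\otimes F_S,\qquad F_S\in\Lambda H\otimes\Lambda H\otimes H^0(\mathcal O_C(d-1)).$$

Evaluating $\psi_iF=0$ at the points of $\Gamma_i$ shows that $F_S$ vanishes on $S$. Suppose $|S|$ is maximal subject to $F_S\ne0$. The coefficient of $\mathbf e_S$ in $\psi_iF=0$ then shows that $F_S$ is a section of
$$\mathcal E=\Lambda\mathcal M\otimes\Lambda\mathcal M\otimes\mathcal O_C(d-1).$$
Filtering as in (W5), with larger sets first, gives
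$$\|Z\|\le\mathbb E\,\|H^0(C,\mathcal E(-S))\|.$$

*Step 3: moving points to the nodes.* We have $\delta\le\varepsilon N_i$. So, except with exponentially small probability,
$$|S|\ge\delta\qquad\text{and}\qquad|S\cap\Gamma_i|\le N_i-\delta\quad(i=1,2).$$

Every such $S$ is a general tuple of points of $C$. Indeed, the linear system containing $\Gamma_i$ has dimension $N_i-\delta$. So a general tuple of at most that size lies on a general member. Moreover, the monodromy group of a general member is the full symmetric group [ACGH, Chapter III, §1]. Hence the variety of members with a marked tuple is irreducible.

By semicontinuity we may therefore move $\delta$ points of $S$ to the nodes. A section vanishing at a node vanishes at both of its preimages on the normalization $\mathbb P^1$. Writing $\widetilde{\mathcal M}$ for the pullback of $\mathcal M$, we get
$$\|H^0(C,\mathcal E(-S))\|\le\big\|H^0\big(\mathbb P^1,\Lambda\widetilde{\mathcal M}\otimes\Lambda\widetilde{\mathcal M}\otimes\mathcal O(e(d-1)-|S|-\delta)\big)\big\|.$$

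*Step 4: the splitting type.* Write $\widetilde{\mathcal M}=\bigoplus_j\mathcal O(-a_j)$. Then $a_j\ge0$ and $\sum a_j=D:=e(e-1)$. We claim that $a_j\le2$.

Choose a coordinate $u$ on $\mathbb P^1$ with $\infty$ not over a node. Then $H$ is the space of polynomials of degree at most $D$ satisfying $\delta$ gluing conditions $f(u_i)=\lambda_if(u_i')$, with $\lambda_i\ne0$. Both $f$ and $uf$ lie in $H$ exactly when $\deg f<D$ and $f$ vanishes at all $2\delta$ points $u_i,u_i'$. Therefore
$$\dim(H+uH)=2(D+1-\delta)-(D-2\delta)=D+2.$$
So $H\otimes H^0(\mathcal O(1))\to H^0(\mathcal O(D+1))$ is onto. This means $H^1(\widetilde{\mathcal M}(1))=0$, which proves the claim.

*Step 5: the count.* Let $J,J'$ be independent random sets of indices $j$, and put
$$\xi=|S|+\sum_{j\in J}a_j+\sum_{j\in J'}a_j .$$
Since $\mathcal M$ has rank $\dim H-1$, Steps 2–4 give
$$\|Z\|\le(1-t)^2\,\mathbb E\big(e(d-1)+1-\delta-\xi\big)_++o(1).$$
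Here $e(d-1)+1-\delta=ed-e^2/2+e/2$ and $\mathbb E\xi=2t(ed-e^2/2)$. Since $a_j\le2$, we also have $\operatorname{Var}\xi=O(d^2)$. This proves (2). ∎

**Proof of Theorem A.** Choose a finite map $\pi:X\to\mathbb P^2$ of degree $N$ with $\pi^*\mathcal O(1)=mA$. Write $L_d\sim d'mA+D$, where $D$ ranges over a finite set of effective divisors. Embed each rank $N$ bundle $\pi_*\mathcal O(D)$ in $\mathcal O(c)^N$, with $c\ge0$ fixed.

Restrict the variables to $s_D\cdot\pi^*B_{d'}$, where $s_D$ defines $D$. By (W2),
$$\beta_1(X)\le N\,z(B_{d'+c},B_{d'})\le N\,z(d')+O(d)\le\kappa r+O(d).$$
The middle step holds because $x_0^{c+1}B_{d'-1}$ has codimension $O(d)$ in $B_{d'+c}$. The last step uses $Nd'^2/2=r+O(d)$.

Since $\beta_1,\beta_2\ge0$, equation (1) now forces
$$\beta_1(X)=\kappa r+O(d),\qquad\theta\beta_2(X)=(1-t)^2(2t-1)_+\,r+O(d).$$
Lemma 2 with $t=p/r$ gives the stated formulas.

Suppose the conjecture held in row $q$. Then the values of $k_{p,q}/\binom rp$ at $p=p_d$ and at $p=\lfloor r/2\rfloor$ would have ratio tending to $1$, for every $a$.

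Take $a<0$ if $q=1$, and $a>0$ if $q=2$. There is a constant $C_0$, independent of $a$, such that the first value is at least $(|a|/2-C_0-o(1))\sqrt r$ and the second is at most $C_0\sqrt r$. This is a contradiction when $|a|>4C_0$. ∎

## 4. The centre of the table

We work with formal sums of modules, each with its own variables, and extend $\beta_q$ additively. Write $M\rightsquigarrow N$ if $N$ arises from $M$ by finitely many of the following moves:

- taking an associated graded;
- replacing a module by the sum of a submodule and its quotient;
- restricting the variables.

By (W1)–(W3), this implies $\beta_q(M)\le\beta_q(N)$.

The Segre product $M\#N=\bigoplus_q M_q\otimes N_q$ has variables $V\otimes V'$. Each move is preserved by tensor product and by Segre product with a fixed module.

Fix $e\ge1$. We use three modules.

- $\Pi$ has $\Pi_q=\mathbb C[w]_{<qe}$ and variables $\mathbb C[w]_{\le e}$.
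- $U=\mathbb C[x,y](-1)$ has variables $x,y$. It is $\Pi$ for $e=1$.
- $G$ has $G_0=\mathbb C[x]_{<e}$, $G_q=\mathbb C^{2e}$ for $q\ge1$, and $2e$ variables. Fix distinct points $x_1,\dots,x_{2e}$. The $i$-th variable sends $f\in G_0$ to $f(x_i)\mathbf e_i$. In positive degrees it projects onto the $i$-th coordinate.

**Lemma 4.** For $q\ge1$, $\ \limsup_d\beta_q(X)/r\le e^{-n}\beta_q(\Pi^{\#n})$.

*Proof.* By (W1) we may discard degree $0$. A flag valuation degenerates the rest of the section ring to a monomial module. Its degree $j$ part has basis $\Gamma_j\subset\mathbb Z^n$, the set of valuations of sections of $jL_d$. Its variables are indexed by $\Gamma_1$.

By [LM], $|\Gamma_j|=h^0(jL_d)$. Also, there is a convex body $\Delta$ of volume $A^n/n!$ such that the valuations of sections of $sA$ lie in $s\Delta$. For fixed $j$, multiplication by a section of $cA-jP$, with $c$ fixed and large, shows that $\Gamma_j$ lies within bounded distance of $jd\Delta$. Comparing cardinalities, $\Gamma_j$ and $jd\Delta\cap\mathbb Z^n$ differ by $O(d^{n-1})$ points.

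Tile $\mathbb R^n$ by cubes of side $e$. Let $\phi$ be the convex function that agrees with $\sum x_i^2$ on $e\mathbb Z^n$ and is affine on each cube. Give a variable $\gamma$ level $\phi(\gamma)$, and a monomial $\alpha$ of degree $j$ level $j\phi(\alpha/j)$. In the associated graded, their product survives exactly when $\gamma$ and $\alpha/j$ lie in a common closed cube.

Assign $\alpha$ to the half-open cube $b+[0,e)^n$ containing $\alpha/j$. A surviving multiplication never increases a coordinate of $b$. So the graded module has a filtration with one quotient for each cube.

Restrict each quotient to the variables in its closed cube. Apart from $O(d^{n-1})$ exceptions, each quotient agrees in degrees at most $q+1$ with either $\Pi^{\#n}$ or zero. There are at most $(r+1)/e^n$ of the first kind. Each exception contributes at most $(qe)^n$ to $\beta_q$. ∎

**Lemma 5.**

1. $\Pi\rightsquigarrow e\,U$.
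2. $G\#\Pi\rightsquigarrow2e^2\,U$.
3. $U\#\Pi\rightsquigarrow U\otimes G$.
4. $(M\otimes N)\#\Pi\rightsquigarrow(M\#\Pi)\otimes N+M\otimes(N\#\Pi)$ for all $M,N$.

*Proof.* For (1), apply the tiling above with unit intervals. For (2), note that $G\#\Pi$ is a direct sum of $2e$ copies of $\Pi$.

For (3), let $f,g\in\mathbb C[w]$ have degree $e$, with the $x_i$ as the roots of $fg$. Put $T=U\#\Pi$ and $\overline T=T/(xf,yg)T$.

The $x^iy^j$-component of $T$ consists of the polynomials of degree less than $(i+j+1)e$. If $i,j>0$, it is spanned by multiples of $f$ and of $g$. So $\overline T$ is $\mathbb C[w]_{<e}$ in degree $1$, and $\mathbb C[w]/(f)\oplus\mathbb C[w]/(g)$ in higher degrees. That is, $\overline T=G(-1)$.

Filter $T$ by powers of $(xf,yg)$, and filter the variables by $\langle xf,yg\rangle$. The surjection $\overline T\otimes\mathbb C[xf,yg]\to\operatorname{gr}T$ is an isomorphism, because both sides have dimension $eq^2$ in degree $q$.

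For (4), give $M_i\otimes N_j\otimes w^k$ level $(k-ie)_+$. For variables $x$ of $M$ and $y$ of $N$, give $xw^l$ level $0$ and $yw^l$ level $l$. The level of a product is at most the sum of the levels.

In the associated graded, the terms with $k<ie$ form a submodule. Restricted to the variables $xw^l$ and $y$, it is $(M\#\Pi)\otimes N$. The quotient, restricted to the variables $xw^e$ and $yw^l$, is $M\otimes(N\#\Pi)$. ∎

By induction on $n$, Lemma 5 gives
$$\Pi^{\#n}\rightsquigarrow\sum_{2a+b=n+1}\gamma_{n,a}\,e^{2a-1}\,U^{\otimes a}\otimes G^{\otimes b},\tag{3}$$
with integers $\gamma_{n,a}\geq 0$ independent of $e$. This is a module version of the Foata–Schützenberger expansion of the Eulerian polynomials [FS].

The only nonzero $\beta_q(U)$ is $\beta_1(U)=(1-t)^2$.

The Koszul complex of $G$ is $\mathbb Z^{2e}$-graded and is exact in non-squarefree degrees. In the squarefree degree $S$, it is the evaluation map $\mathbb C[x]_{<e}\to\mathbb C^S$. So, with $\xi\sim\mathrm{Bin}(2e,t)$,
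$$\beta_0(G)=\mathbb E(e-\xi)_+,\qquad\beta_1(G)=\theta^{-1}\mathbb E(\xi-e)_+,\qquad\beta_q(G)=0\quad(q\ge2).\tag{4}$$

**Proof of Theorem C.** Take $t=1/2$. Then $\beta_0(G)$ and $\beta_1(G)$ are $O(\sqrt e)$. By (W4), the terms of (3) with $b>0$ contribute $o(e^n)$ to every row. A term with $b=0$ contributes only to row $(n+1)/2$.

Letting $e\to\infty$ in Lemma 4 gives $\beta_q(X)=o(r)$ for $q\ne(n+1)/2$. For odd $n$ we have Euler's identity $|E_n(-1)|=T_n$. So (1) gives $\beta_{(n+1)/2}(X)\sim rT_n/2^{n+1}$. Lemma 2 and Stirling's formula finish the proof. ∎

## 5. Threefolds

The next lemma refines the argument behind Green's vanishing theorem [Gr, Theorem 3.a.1].

Let $\nu$ be a real valuation on a field $\mathbb K\supset\mathbb C$, trivial on $\mathbb C$. Let $V=\bigoplus V_j$, where each $V_j\subset\mathbb K$ has an ordered basis. Define the *jump* of a basis vector $f_i$ of $V_j$ to be
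$$\min_{l>i}\nu(f_l)-\min_{l\ge i}\nu(f_l),$$
with both minima taken within $V_j$. The last vector of $V_j$ has jump $\infty$. We also allow further summands of $V$ that carry no equation. Their basis vectors have jump $0$.

**Lemma 6.** Let $0\ne F\in\Lambda^pV\otimes\mathbb K$ have coefficients of nonnegative valuation, and suppose $\psi_jF=0$ for all $j$. If $S$ is its first set, then $\nu(F_S)$ is at least the sum of the jumps of the elements of $S$.

*Proof.* Let $\mathcal O$ be the valuation ring. Let $K\subset V\otimes\mathcal O$ be the common kernel of the evaluations $V_j\otimes\mathcal O\to\mathbb K$. It is a direct summand, and $F\in\Lambda^pK$.

For each non-last $f_i$, choose a later $f_l$ in the same summand with least valuation. Let $u$ be whichever of $f_i,f_l$ has smaller valuation, and put
$$m_i=(f_l\mathbf e_i-f_i\mathbf e_l)/u.$$
In summands without an equation, put $m_i=\mathbf e_i$.

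The $i$-th coordinate of $m_i$ has valuation equal to the jump of $f_i$. This is the least possible for an element of $K$ whose first nonzero coordinate is the $i$-th. So the $m_i$ form a basis of $K$.

Write $F=\sum_T c_T\bigwedge_{i\in T}m_i$ with $c_T\in\mathcal O$. The wedge indexed by $T$ has first set $T$. Hence $F_S$ is $c_S$ times the product of the leading coordinates of the $m_i$ with $i\in S$. ∎

A *Newton basis* of $\mathbb C[w]_{\le b}$ is $1,\ w-c_1,\ (w-c_1)(w-c_2),\dots$, with the $c_i$ distinct. For $i\le b$, its $i$-th vector has jump $1$ for the order of vanishing at $c_i$. We call $c_i$ the *node* of that vector.

**Lemma 7.** Take $n_l$ general points on each of several distinct lines $x=x_l$. The polynomials of bidegree less than $(\alpha,\omega)$ in $(x,w)$ that vanish at these points form a space of dimension at most $\big(\alpha\omega-\sum_l\min(n_l,\omega)\big)_+$.

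*Proof.* Keep at most $\omega$ points on each line and at most $\alpha\omega$ in all. List them line by line, and specialize their $w$-coordinates cyclically to $\omega$ distinct values. Each value receives at most $\alpha$ points, with distinct $x$-coordinates. These conditions are independent. ∎

**Proof of Theorem D.** Put $g=1-6t+6t^2$, and first let $t\le1/2$. Then $\beta_1(G)=o(e)$ by (4). So (3) gives $\beta_3(\Pi^{\#3})=o(e^3)$.

For row 1, use $\Pi^{\#3}\rightsquigarrow e\,(U\otimes G)\#\Pi$. The variables of $(U\otimes G)\#\Pi$ are $2e+2$ copies of $\mathbb C[w]_{\le e}$. A cycle in row 1 is a polynomial $F(x,w)$ of bidegree less than $(e,e)$, with values in $\Lambda V$, such that
$$\psi'(w)F(x,w)=\psi''(w)F(x,w)=0,\qquad\psi_i(w)F(x_i,w)=0\quad(1\le i\le2e).$$

Give each copy a Newton basis with general nodes. Let $S=S'\sqcup S''\sqcup\bigsqcup_i S_i$ be the first set of $F$. Let $J$ be the set of $i$ for which $S_i$ contains the last basis vector. If $F_S(x_i,w)\ne0$, then $S$ is also the first set of $F(x_i,w)$. So Lemma 6 gives the following.

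- Neither $S'$ nor $S''$ contains a last vector. For random $S$ this has probability $(1-t)^2$.
- $F_S$ is divisible by $w-c$ for every node $c$ of $S'\sqcup S''$.
- $F_S$ is divisible by $x-x_i$ for every $i\in J$.
- $F_S$ vanishes at $(x_i,c)$ for every $i\notin J$ and every node $c$ of $S_i$.

Remove the linear factors and apply Lemma 7 with $\alpha=(e-|J|)_+$ and $\omega=(e-|S'|-|S''|)_+$. By (W5) and the law of large numbers,
$$\limsup_e e^{-3}\beta_1(\Pi^{\#3})\le(1-t)^2\big((1-2t)^2-2(1-t)\min(t,1-2t)\big)_+=(1-t)^2g_+ .$$

Now $\Pi^{\#3}$ is the section module of $\mathcal O(-1,-1,-1)$ on $(\mathbb P^1)^3$. It is Cohen–Macaulay and self-dual, so $k_{p,q}=k_{v-4-p,4-q}$ [Gr, §2.c]. Thus its $\beta_3$ at $t$ is $\theta^{-4}$ times its $\beta_1$ at $1-t$, and likewise with the two rows exchanged. Lemma 4 gives
$$\begin{aligned}t\le\tfrac12:&\quad\beta_3(X)=o(r),\quad\beta_1(X)\le(1-t)^2g_+\,r+o(r),\\ t\ge\tfrac12:&\quad\beta_1(X)=o(r),\quad\theta^2\beta_3(X)\le(1-t)^2g_+\,r+o(r).\end{aligned}$$

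By (1), $\beta_1-\theta\beta_2+\theta^2\beta_3=(1-t)^2g\,r+o(r)$. Since all $\beta_q\ge0$, it follows that $\theta^{q-1}\beta_q(X)/r$ tends to $(1-t)^2|g|$ for $t\in I_q$, and to $0$ otherwise. Apply Lemma 2. ∎

## 6. The first row in dimension at least three

In this section $t=0.49$, and $c$ denotes a positive constant that may change from line to line. Let $V(a,b)$ be the space of polynomials of bidegree at most $(a,b)$ in $(x,w)$.

### 6.1 Two estimates

**Lemma 8.** Let $Z$ be the common kernel of $\psi_1,\dots,\psi_s$ on $\Lambda(V_1\oplus\dots\oplus V_s)\otimes W$.

1. Suppose $s\ge50$, $V_j=\mathbb C[w]_{\le b_j}$ with $b_j\ge d/5$, and $W=\mathbb C[w]_{\le2d}$. Then $\|Z\|\le(2d+1)\exp(-csd)$.
2. Suppose $s\in\{2,3\}$, $V_j\supset V(a,b)$, and $W=V(\alpha,\omega)$ with $\alpha\le1.01(s-1)a$ and $\omega\le1.01(s-1)b$. Then $\|Z\|\le\exp(-cab)$ when $a$ and $b$ are large.

*Proof.* (1) Apply Lemma 6 with monomial bases and the order at $w=0$. A first set has at most $2d$ elements. Now use (W5) and the Chernoff bound.

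(2) By (W2) we may take $V_j=V(a,b)$. Put $k=\lfloor a/100\rfloor$. In each copy choose general $x_1,\dots,x_{a-k}$, and put $\sigma_l=\prod_{l'<l}(x-x_{l'})$. Order a basis in two parts.

- First, for $l=1,\dots,a-k$, take $\sigma_l$ times a Newton basis in $w$ with general nodes.
- Then take the $\sigma_{a-k+1}x^iw^j$ with $i\le k$ and $j\le b$, ordered by $i+(k+1)j$.

Let $S$ be the first set of some $F\in Z$. Consider the monomial valuation with $\nu(x)=1$ and $\nu(w)=k+1$. Every vector in the second part has jump at least $1$.

Outside an event of probability $\exp(-cab)$, a random set contains at least $0.48s(k+1)b$ such vectors. If $S$ does, then Lemma 6 and $\alpha/(k+1)\le202$ show that
$$F_S=w^{\lceil0.48sb\rceil-202}\,H,\qquad\deg_wH\le0.58b+202<\omega':=\lfloor0.6b\rfloor .$$

Now consider a vector in the first part, with index $l$ and node $w_0$. It is nonzero at $(x_l,w_0)$, and all later vectors of its copy vanish there. If it belongs to $S$, then Lemma 6, applied to the multiplicity at that point, gives $H(x_l,w_0)=0$.

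We thus get $n_l$ general zeros on each of $s(a-k)$ lines. For random $S$, the $n_l$ are independent with law $\mathrm{Bin}(b,t)$. The sum $\sum\min(n_l,\omega')$ has mean at least $0.48sab$. It changes by at most $1$ when one element of $S$ changes. By the bounded differences inequality, outside an event of probability $\exp(-cab)$,
$$\sum\min(n_l,\omega')\ge0.47sab>0.61(s-1)ab\ge(\alpha+1)\omega' .$$
Then $H=0$ by Lemma 7, a contradiction. So first sets occur only in the two exceptional events. Apply (W5). ∎

### 6.2 Projective three-space

**Proposition 9.** $\beta_1(\mathbb P^3,\mathcal O(d))\le\exp(-cd^{3/2})$ for large $d$.

*Proof.* Call a quantity *negligible* if it satisfies such a bound. A sum of polynomially many negligible terms is negligible.

Let $V=H^0(\mathcal O(d))$. The boundaries in $\Lambda V\otimes V$ have weight $\theta^{-1}(1-(1-t)^v)$. So we must show that $z(V,V)$ is at most $\theta^{-1}$ plus a negligible term.

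*Step 1: blocks.* Grade by the degree in the first two coordinates. Then $V=\bigoplus_{j=0}^dV_j$ with $V_j=V(j,d-j)$. Put $h=\lfloor\sqrt{d/8}\rfloor$ and $i_0=\lfloor d/4\rfloor$. Consider the following pairs of integer intervals $(I,J)$.

- $I=\{i\}$ and $J=[i+h-1,i+h]$, for $0\le i\le i_0$.
- $I=[u,u+h]$ and $J=I+s$, for $s=h-1,\dots,1$, where $u=i_0+1+(h-1-s)(h+1)$.
- The central pair $I=J=[i_0+h^2,\ d-i_0-h^2]$.
- The mirror images of the first two kinds under $j\mapsto d-j$.

Number them $(I_k,J_k)$ from left to right. The $I_k$ partition $[0,d]$, and consecutive $J_k$ share an endpoint. Restrict the variables to the $V_j$ with $j\in\bigcup J_k$.

Let $\phi$ be a convex function with slope $k$ on $J_k$. Let $\chi$ be a convex function with slope $k$ on $I_k$ and slope $k+\frac12$ between $I_k$ and $I_{k+1}$. Give the source $V_i$ level $\chi(i)$ and the variables $V_j$ level $\phi(j)$. Give each component of the target the least level of a product landing in it.

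The surviving products are those for which $\chi$ at $i$ and $\phi$ at $j$ have a common subgradient. These are exactly the pairs $(i,j)\in I_k\times J_k$. The sets $I_k+J_k$ are disjoint. So, writing $V_I=\bigoplus_{i\in I}V_i$,
$$z(V,V)\le\sum_kz(V_{I_k},V_{J_k}).$$

Blocks of the first kind are negligible by Lemma 8(2), with two summands, $a=i+h-1$ and $b=d-i-h$.

By symmetry it remains to treat $I=[u,u+\ell]$ and $J=I+s$, where $\ell\ge h$ and $0\le s<h$. The variables are the spaces $V(a_l,b_l)$ for $0\le l\le\ell$, with $a_l=u+s+l$ and $b_l=d-a_l$. Both $a_l$ and $b_l$ are at least $d/5$. A chain is a tuple $(F_l)$, where $F_l$ has bidegree at most $(a_l-s,b_l+s)$.

*Step 2: a degeneration in $l$.* Put $Q_{ll'}=\psi_lF_{l'}+\psi_{l'}F_l$. Anticommutativity gives
$$\psi_jQ_{ll'}+\psi_lQ_{l'j}+\psi_{l'}Q_{jl}=0.\tag{5}$$
Give index $l$ level $l^2$ in both the source and the variables, and give the target levels as before. The cycle equations degenerate to $Q_{ll'}=0$ for $|l-l'|\le1$.

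Impose the remaining equations $Q_{ll'}=0$, $l<l'$, one at a time in order of increasing $l'-l$. At each step, (5) shows that $Q_{ll'}$ is killed by $\psi_j$ for all $l\le j\le l'$. Its bidegree is at most $(a_l+a_{l'}-s,\ b_l+b_{l'}+s)$.

Apply Lemma 8(2) to three consecutive indices $j\in[l,l']$ nearest the midpoint. The possible values of $Q_{ll'}$ have weight at most $\exp(-cd^2)$. So imposing all the equations loses negligible weight.

*Step 3: a degeneration in $x$.* Index by pairs $\lambda=(l,i)$ with $0\le i\le a_l$. Expand
$$\psi_l=\sum_ix^i\psi_{(l,i)}(w),\qquad F_l=\sum_ix^iF_{(l,i)}(w).$$
Define $Q_{\lambda\mu}$ as before, so that (5) still holds.

Give $(l,i)$ level $(a_0+\dots+a_{l-1}+i)^2$. The system of all equations $Q_{ll'}=0$ degenerates to the equations $Q_{(l,i),(l',i')}=0$ in the following cases:

- $l=l'$ and $|i-i'|\le1$;
- $l<l'$, and either $i=a_l$ or $i'=0$.

Again impose the remaining equations in order of increasing $l'-l\ge0$. Consider the step for $\lambda=(l,i)$ and $\mu=(l',i')$. For $j\notin\{l,l'\}$, put $\tau=(j,a_j)$ if $j<l$, and $\tau=(j,0)$ otherwise.

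The equations $Q_{\tau\lambda}=Q_{\tau\mu}=0$ already hold. So $\psi_\tau Q_{\lambda\mu}=0$ by (5). This gives at least $h-1$ annihilating operators. By Lemma 8(1), the loss of weight is negligible.

*Step 4: the remainder.* We are left with the chains for which every $Q_{\lambda\mu}$ vanishes.

If $s\ge1$, then $F_{(l,a_l)}=0$ for all $l$. So every $F_\mu$ is killed by all the $\psi_{(l,a_l)}$. By Lemma 8(1), the weight is negligible.

The case $s=0$ occurs only for the central block. There the remaining chains are the row 1 cycles of a rational normal scroll. The scroll has dimension $N=\sum(a_l+1)\ge cd^2$, and lies in a space with $v'$ variables, say. The Eagon–Northcott resolution gives $k_{p,1}=p\binom{v'-N}{p+1}$. So the homology has weight at most $v'\theta^{-1}(1-t)^N$, which is negligible. The boundaries have weight at most $\theta^{-1}$. ∎

### 6.3 Raising the dimension

**Proposition 10.** For $n\ge3$ and large $d$, $\ \beta_1(\mathbb P^n,\mathcal O(d))\le\exp(-cd^{n-3/2})$.

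*Proof.* We use induction, so let $n\ge4$. Let $V=H^0(\mathcal O(d))$, and let $I_2\subset\operatorname{Sym}^2V$ be the quadrics containing the Veronese variety. Put
$$Z=\ker(\Lambda V\otimes I_2\to\Lambda V\otimes\operatorname{Sym}^3V).$$
Then $Z_p\cong K_{p+1,1}$, so $\|Z\|=\beta_1/\theta$. Bars denote the same objects for $\mathbb P^{n-1}$.

Let $N_0\subset\Lambda\overline V$ be the smallest subspace with $\overline Z\subset N_0\otimes\overline I_2$. Put $N_{j+1}=N_j+\overline V\wedge N_j$. These spaces are graded and closed under contraction. By induction,
$$\eta:=\|N_2\|\le3v^4\|\overline Z\|\le\exp(-cd^{n-5/2}).$$

As in [Pa], we use the hyperplanes arising from $\mathbb P^n=\operatorname{Sym}^n\mathbb P^1$. Identify $V$ with the symmetric polynomials in $n$ variables of degree at most $d$ in each. Setting the last variable equal to $x$ is restriction to a hyperplane. Denote this map by $\rho_x:V\to\overline V$.

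For $Q\in Z$, apply $\rho_x$ to the factor $I_2$. This gives a polynomial $\widetilde Q(x)\in\Lambda V\otimes\overline I_2$ of degree at most $2d$ in $x$. For any splitting $V=\overline V\oplus\ker\rho_x$, it lies in $\overline Z\otimes\Lambda\ker\rho_x$.

We claim that its derivatives satisfy
$$\widetilde Q^{(j)}(x_0)\in N_j\otimes\Lambda\ker\rho_{x_0}\otimes\overline I_2.\tag{6}$$
To see this, choose a holomorphic family $g(x)\in GL(V)$ near $x_0$, with $g(x_0)=1$ and $\rho_xg(x)=\rho_{x_0}$. Then $\widetilde Q(x)=\Lambda g(x)\cdot R(x)$, where $R(x)\in N_0\otimes\Lambda\ker\rho_{x_0}\otimes\overline I_2$. Each differentiation of $\Lambda g$ introduces at most one contraction and one wedge product. This proves (6).

Fix distinct $c_0,\dots,c_d\in\mathbb C$. Evaluation at the $n$-element multisets of the $c_i$ gives coordinates on $V$. The map $\rho_{c_i}$ is projection onto the set $Y_i$ of multisets containing $c_i$.

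Let $\mathcal A_i$ be the event that $S\cap Y_i$ is the first set of an element of $N_2$, in the induced order. It has probability $\eta$.

Let $S$ be the first set of a nonzero homogeneous $\widetilde Q$. If $\mathcal A_i$ fails, then (6) forces $\widetilde Q_S$ to have a triple zero at $c_i$. Since $\deg\widetilde Q_S\le2d$, at least $d/3$ of the events $\mathcal A_i$ hold.

Each coordinate belongs to at most $n$ of the sets $Y_i$. Finner's inequality [Fi] therefore gives $\mathbb P(\bigcap_{i\in T}\mathcal A_i)\le\eta^{|T|/n}$ for every index set $T$. By (W5), the space of all $\widetilde Q$ has weight at most $v^22^{d+1}\eta^{d/(3n)}$.

Finally, regard elements of $I_2$ as forms on $\mathbb P^n\times\mathbb P^n$. Any two points lie on a translate of one of our hyperplanes. So the $GL_{n+1}$-translates of the restriction map are jointly injective on $I_2$, and at most $v^2$ of them suffice. Since $Z$ is $GL_{n+1}$-stable, each translate has an image of the same weight. Thus
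$$\|Z\|\le v^42^{d+1}\eta^{d/(3n)}\le\exp(-cd^{n-3/2}).\qquad∎$$

### 6.4 Proof of Theorem B

Choose a finite map $\pi:X\to\mathbb P^n$ with $\pi^*\mathcal O(1)=mA$. Write $\pi_*\mathcal O_X=\mathcal O\oplus\mathcal E^\vee$. By Lazarsfeld's theorem [La, Theorem 6.3.55], $\mathcal E(-1)$ is globally generated. Hence $\mathcal E^\vee\subset\mathcal O(-1)^N$ for some $N$.

Let $R$ and $R'$ be the section modules of $\mathcal O$ and $\mathcal O(-1)$ with respect to $\mathcal O(d/m)$. The modules of $\mathcal E^\vee$ and $\mathcal O(-1)$ vanish in degree $0$, so their first rows are kernels. Restricting to the variables pulled back from $\mathbb P^n$ therefore gives
$$\beta_1(X)\le\beta_1(R)+N\beta_1(R').$$

Multiplication by a linear form embeds $R'$ in $R$. The quotient has $\beta_0=(1-t)^{\bar v}$, where $\bar v=h^0(\mathbb P^{n-1},\mathcal O(d/m))$. By (W1) and Proposition 10,
$$\beta_1(X)\le\exp(-cd^{n-3/2}).$$

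As above, $\bigoplus_pK_{p+1,1}(X,L_d)$ is a subspace of $\Lambda V\otimes I_2$ closed under contraction. So Lemma 1 applies to $\zeta_p=k_{p+1,1}/\binom vp$. This sequence is nonincreasing, and its mean under $\mathrm{Bin}(v,0.49)$ is $\beta_1(X)/\theta$. Hence $\zeta_p\le\exp(-cd^{n-3/2})$ for $p\ge0.492v$. This gives the stated bound.

Now let $p=\lfloor r/2\rfloor$, and let $p'=p_d$ have parameter $a>0$. Lemma 1 gives
$$\zeta_{p'-1}\le\zeta_{p-1}\cdot\zeta_{p-1}^{(p'-p)/(p-1)}.$$
The exponent is asymptotic to $a/\sqrt r$, and $\sqrt r\asymp d^{n/2}$. Therefore
$$k_{p',1}\le\big(\exp(-a^2/2)+o(1)\big)\exp\big(-ca\,d^{(n-3)/2}\big)\,k_{p,1}.$$
The conjecture would require $k_{p,1}\neq 0$ for large $d$ and $k_{p',1}/k_{p,1}\to\exp(-a^2/2)$. For $n\ge3$ this is impossible. ∎
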